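\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ge}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Ih}{\mathcal{I}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Lh}{\mathcal{L}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Rh}{\mathcal{R}}
\newcommand{\RRe}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Mahler measures, entropy and the values of Deligne-Beilinson regulators}
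\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Mahler measures of rational functions over $\Q$ in $n$ variables are exactly the values of Deligne-Beilinson regulators of weight $n$ on rational homology classes. No condition on zeros on the torus is needed. Every such number is also the Mahler measure of a single rational polynomial in $n+1$ variables, and a difference of entropies of expansive $\Z^{2n-1}$-actions.
\end{abstract}

\section{Introduction} \label{sec:1}
Let $\mu$ be the Haar probability measure on $T^d=(S^1)^d$. A non-zero rational function $f$ in the variables $t_1,\ldots,t_d$ has the (logarithmic) Mahler measure
\[
m(f)=\int_{T^d}\log|f|\,d\mu\;.
\]
If $f$ is a Laurent polynomial with integer coefficients, then $m(f)$ is the entropy of an algebraic $\Z^d$-action \cite{LSW} and the logarithm of a Fuglede-Kadison determinant \cite[Example 3.13]{Lu}. Sometimes it is an $L$-value, as in Smyth's formula \cite{Sm}
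\begin{equation} \label{eq:smyth}
m(1+t_1+t_2)=L'(\chi_{-3},-1)\;.
\end{equation}
Deninger \cite{D} connected such formulas with the regulator $r_\Dh$ of the Beilinson conjectures. Recently Deninger and Trieu \cite{DT} explained this connection by means of Karoubi's relative Chern character. For a Laurent polynomial $f$ \textit{without zeros on $T^d$}, multiplied by a monomial so that it has a logarithm on $T^d$, they show that
\begin{equation} \label{eq:DT}
\begin{aligned}
m(f)=\log{\det}_{\Nh\Z^d}(f)&=\RRe\Delta_{\tau^d}(\{T^d\}\cdot f)\\
&=\langle r_\Dh\{f,t_1,\ldots,t_d\},(2\pi i)^{-d}[T^d]\rangle\;.
\end{aligned}
\end{equation}
Here $\Delta_{\tau^d}$ is their higher de la Harpe-Skandalis determinant on $K_{d+1}$ of $C^\infty(T^d)$, and $\{T^d\}=\{t_1,\ldots,t_d\}$.

Two questions suggest themselves. The first, raised in \cite{DT}, is what happens if $f$ has zeros on $T^d$, as it does in \eqref{eq:smyth}. Regulator formulas for such $f$ have been obtained under various geometric assumptions, see \cite[Theorem 3.4]{D}, \cite{Bo}, \cite{La}, \cite{Tr}. The second question is which regulators are Mahler measures. In one variable, Dubickas \cite{Du} showed that the logarithm of every positive algebraic number is a difference of two Mahler measures of integer polynomials. In two variables, Boyd \cite{Boy} found many numerical relations with $L'(E,0)$ for particular elliptic curves $E$. The strongest general result known to us is the proof of the weak Chinburg conjecture by Guo and Tao \cite{GT}: for an odd quadratic character $\chi$ and even $n$, a non-zero rational multiple of $L'(\chi,1-n)$ is the Mahler measure of a rational function over $\Q$ in $n$ variables. For $n=2$ they even obtain a polynomial over $\Q$.

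We answer both questions. Let $\Rh_n\subset\R$ be the $\Q$-vector space spanned by the numbers $\langle r_\Dh(\xi),(2\pi i)^{1-n}\gamma\rangle$, where $\xi$ is a motivic cohomology class of weight $n$ and degree $p\le n$ on any variety over $\oQ$, and $\gamma$ is a rational homology class of degree $p-1$. The precise definition is in section \ref{sec:2}. Our main result, Theorem \ref{t:main}, asserts that for every $n\ge1$
\begin{equation} \label{eq:main}
\Rh_n=\{\,m(P)-m(Q)\mid 0\neq P,Q\in\Z[t_1^{\pm1},\ldots,t_n^{\pm1}]\,\}\;.
\end{equation}
No rational factors intervene on the right. With $2n-1$ variables instead of $n$, one can choose $P$ and $Q$ without zeros on the torus. Consequently \textit{every} Mahler measure of a polynomial with algebraic coefficients is given by \eqref{eq:DT}, applied to a suitable quotient $P/Q$. With $n+1$ variables, a single polynomial over $\Q$ suffices, so that
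\begin{equation} \label{eq:all}
\bigcup_{n\ge1}\Rh_n=\{\,m(P)\mid 0\ne P\in\Q[t_1^{\pm1},\ldots,t_d^{\pm1}]\,,\ d\ge1\,\}\;.
\end{equation}
The case $n=1$ of \eqref{eq:main} is the theorem of Dubickas, and the weak Chinburg conjecture is the case of a particular class on a point. As a new example, for every elliptic curve $E/\Q$ the number $L'(E,0)$ is the Mahler measure of an element of $\Q(t_1,t_2)$.

The inclusion $\supset$ in \eqref{eq:main} is the easier one. In section \ref{sec:3} we obtain it by folding Deninger's chain into a closed cycle on a singular hypersurface. The converse has three steps. In section \ref{sec:4} we write regulators as integrals of logarithmic forms over cubes, in the spirit of Ayoub's description of periods \cite{Ay}. In section \ref{sec:5}, the heart of the paper, we turn these integrals into mean values over tori. In section \ref{sec:6} we identify the mean values with Mahler measures of norms. Two devices in these steps occur in \cite{GT}: the recovery of a sign from $|\lambda+N\lambda_0|-N|\lambda_0|$, and the isolation of one embedding of a number field inside a norm. We need the latter for function fields.

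Several problems remain open. We do not know whether for $n\ge2$ every element of $\Rh_n$ is the Mahler measure of a single polynomial over $\Q$ in $n$ variables. For $n=1$ this is false. In particular, we do not recover the two-variable polynomials of \cite{GT}. Our polynomials have denominators, so the strong Chinburg conjecture is not settled. Finally, we do not treat the $p$-adic and non-commutative questions of \cite{DT}.

\section{Regulators and logarithms of Nash functions} \label{sec:2}

This section fixes notation and introduces the functions on which the proof is based.

Varieties are reduced, separated and of finite type over $\oQ\subset\C$. They may be singular or reducible. For smooth $X$ we have $H^p_\Mh(X,\Q(n))=K_{2n-p}(X)^{(n)}_\Q$. For general $X$, motivic and Deligne-Beilinson cohomology are computed on a proper hypercovering $X_\bullet\to X$ by smooth varieties. For $p\le n$ we have $F^nH^{p-1}(X(\C),\C)=0$, and hence an exact sequence
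\begin{equation} \label{eq:seq}
0\to H^{p-1}(X(\C),\R(n-1))\to H^p_\Dh(X_\C,\R(n))\to F^nH^p(X(\C),\C)\;.
\end{equation}
The last group vanishes if $p<n$ or $\dim X<n$.

\begin{definition}
Let $\Rh_n$ be the $\Q$-span of the real numbers
\[
\langle r_\Dh(\xi),(2\pi i)^{1-n}\gamma\rangle\;,
\]
where $X$ is a variety, $1\le p\le n$, $\gamma\in H_{p-1}(X(\C),\Q)$, and $\xi\in H^p_\Mh(X,\Q(n))$ is a class whose regulator lies in the first group of \eqref{eq:seq}.
\end{definition}

For units $a_1,\ldots,a_n$ on a smooth variety, $r_\Dh\{a_1,\ldots,a_n\}$ is represented by a pair $(\omega,\eta)$. Here $\omega=d\log a_1\wedge\cdots\wedge d\log a_n$, and $\eta$ is a smooth $\R(n-1)$-valued form, natural in the $a_j$, whose differential is the $\R(n-1)$-component of $\omega$. On the locus $|a_2|=\cdots=|a_n|=1$ it is given by
\begin{equation} \label{eq:eta}
\eta=\log|a_1|\,d\log a_2\wedge\cdots\wedge d\log a_n\;,
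\end{equation}
see \cite[\S\,1]{D}. Other normalizations of $r_\Dh$ change this by a rational factor and do not affect $\Rh_n$.

Let $Z\subset\C^m$ be a finite product of unit circles and compact intervals with rational end points. A \textit{Nash function} on $Z$ is a holomorphic function near $Z$ which is algebraic over $\Q(z_1,\ldots,z_m)$. Equivalently, its graph is locally semialgebraic over the real algebraic numbers, cf.\ \cite[\S\,8.1]{BCR}. Compositions and holomorphic inverses of Nash maps are therefore Nash. Since $\bar z_j$ equals $z_j$ or $z_j^{-1}$ on $Z$, the complex conjugate of a Nash function on $Z$ is Nash as well. Set
\[
\Lh(Z)=\{\,\ell\text{ holomorphic near }Z\mid e^\ell\text{ is Nash}\,\}\;.
\]
This is a $\Q$-vector space which is stable under real parts and under composition with Nash maps. We call $\ell$ real if it is real on $Z$.

Elements of $\Lh(Z)$ can be interpolated. For $\lambda\in\Lh(Z)$, $p\in\Q[s]$ and a large integer $N$, the function
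\[
N\log\bigl(1+p(s)(e^{\lambda/N}-1)\bigr)\in\Lh([0,1]\times Z)
\]
equals $\lambda$ where $p=1$ and $0$ where $p=0$. Hence there is an element of $\Lh([0,1]\times Z)$ with prescribed values in $\Lh(Z)$ at finitely many rational points $s$.

\begin{definition}
For $n=k+1\ge1$, let $\Ih_n$ be the $\Q$-span of the numbers
\[
\RRe\,(2\pi i)^{-k}\int_{[0,1]^k}\ell_0\,d\ell_1\wedge\cdots\wedge d\ell_k\quad\text{with}\ \ell_0,\ldots,\ell_k\in\Lh([0,1]^k)\;.
\]
\end{definition}

\section{Passing from Mahler measures to regulators} \label{sec:3}

In this section we express the Mahler measure of an arbitrary non-zero $f\in\oQ[t_1^{\pm1},\ldots,t_n^{\pm1}]$ as a regulator on a closed cycle. The construction refines \cite[\S\,3]{D}. Bornhorn \cite[\S\,1]{Bo} observed for two variables that reciprocity closes up the path of integration.

After a monomial substitution in $\mathrm{GL}_n(\Z)$, the monomials of $f$ have distinct degrees in $t_n$. We multiply $f$ by a power of $t_n$, and also by $t_n-1$ if $f$ is a monomial. These operations preserve $m(f)$, and they allow us to assume that
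\[
f=a_0(t')+\cdots+a_N(t')\,t_n^N\;,\quad t'=(t_1,\ldots,t_{n-1})\;,\quad N\ge1\;,
\]
where $a_0$ and $a_N$ are monomials with non-zero coefficients $c_0$ and $c_N$. Let $f^*(t)=\bar f(t^{-1})$, and let $V\subset\Ge_m^n$ be the zero variety of $ff^*$. For $\alpha\in\C^\times$ put $\hat\alpha=\alpha$ if $|\alpha|\ge1$ and $\hat\alpha=1/\bar\alpha$ if $|\alpha|\le1$. This map is continuous. If $t'\in T^{n-1}$ and $f(t',\alpha)=0$, then $f^*(t',1/\bar\alpha)=0$, so that $(t',\hat\alpha)\in V(\C)$.

Choose a semialgebraic triangulation of $T^{n-1}$ such that the number of distinct roots of $f(t',\cdot)$ is constant on each open simplex. There the roots are continuous semialgebraic functions with constant multiplicities. Each of them extends continuously to the closed simplex, because its set of limit values at a boundary point is connected and finite. Let $\alpha_{\sigma,1},\ldots,\alpha_{\sigma,N}$ be the roots, with multiplicity, over an oriented $(n-1)$-simplex $\sigma$, and set
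\[
\gamma_f=\sum_\sigma\sum_{j=1}^N(\mathrm{id},\hat\alpha_{\sigma,j})_*\sigma\;.
\]
The roots over two adjacent simplices restrict to the same $N$ functions on the common face. Hence $\gamma_f$ is a cycle in $V(\C)$.

\begin{theorem} \label{t:direct}
With $b=c_0c_Nt_n^N$ we have
\[
m(f)=\frac1{2N}\,\langle r_\Dh\{b,t_1,\ldots,t_{n-1}\},(2\pi i)^{1-n}\gamma_f\rangle\;,
\]
where the symbol is taken in $H^n_\Mh(V,\Q(n))$. In particular, $m(f)\in\Rh_n$.
\end{theorem}

\begin{proof}
Let $(\omega,\eta)$ represent the regulator of the symbol on $\Ge_m^n$. Since $\dim V<n$, the form $\omega$ pulls back to zero on a hypercovering of $V$ and on every semialgebraic chain in $V(\C)$. Semialgebraic chains compute singular homology and satisfy Stokes' theorem \cite{OS}, \cite[\S\,2.6]{HM}. So integration of $\eta$ is a cocycle on $V(\C)$, and it represents the regulator of the symbol on $V$. By \eqref{eq:eta} the pairing equals
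\[
\int_{T^{n-1}}\sum_\alpha\log|c_0c_N\hat\alpha^N|\,d\mu=N\int_{T^{n-1}}\Bigl(\log|c_0c_N|+\sum_\alpha\bigl|\log|\alpha|\bigr|\Bigr)d\mu\;,
\]
where $\alpha$ runs over the roots of $f(t',\cdot)$. Jensen's formula gives
\[
m(f(t',\cdot))=\log|c_N|+\sum_\alpha\log^+|\alpha|=\log|c_0|+\sum_\alpha\log^+|\alpha^{-1}|\;.
\]
Thus the last integrand is $2m(f(t',\cdot))$.
\end{proof}

\begin{rem}
One cannot keep the symbol of \eqref{eq:DT} and simply work in the function field. For $a=-t_1$, $b=-t_2$ and $f=1-a-b$, multiply the Steinberg relation $\{b/(1-a),f/(1-a)\}=0$ by $\{a\}$. This gives $\{a,b,f\}=0$. So $\{f,t_1,t_2\}$ is torsion in $K_3(\Q(t_1,t_2))$, although $m(f)\ne0$ by \eqref{eq:smyth}.
\end{rem}

\section{Passing from regulators to integrals over cubes} \label{sec:4}

In this section we prove that $\Rh_n\subset\Ih_n$. The idea is to factor the regulator through a version of the Deligne complex with coefficients in $\Ih_n$.

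A \textit{Nash simplex} in a smooth variety $U$ is a map $\Delta^q\to U(\C)$ which extends holomorphically to a complex neighbourhood of $\Delta^q$ and pulls local regular functions back to functions algebraic over $\Q(s_1,\ldots,s_q)$. Nash simplices compute singular homology by the usual argument. Namely, barycentric subdivision and the prism operator only use affine maps with rational coefficients. This gives Mayer-Vietoris sequences for open subsets of $U(\C)$, and it shows that an open set which is convex in \'etale coordinates is acyclic. For a $\Q$-vector space $\Lambda$, let $C^\bullet(U,\Lambda)$ be the complex of $\Lambda$-valued cochains on Nash simplices.

Let $F^n(U)$ be the $n$-th step of the Hodge filtration on Burgos' complex of smooth forms with logarithmic singularities at infinity \cite{Bu}. It starts in degree $n$. The real Deligne complex is quasi-isomorphic, functorially in $U$, to
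\[
\Dh(n)=\Cone\bigl(F^n\xrightarrow{\ J\ }C^\bullet(-,\R)\bigr)[-1]\;,\quad J(\omega)(\sigma)=\RRe\,(2\pi i)^{1-n}\int_\sigma\omega\;.
\]

We work in the derived category of presheaves of $\Q$-vector spaces on smooth varieties. A complex is called \textit{local} if it satisfies descent for \'etale hypercoverings and its cohomology is $\mathbb{A}^1$-invariant. For example, $C^\bullet(-,\Lambda)$ is local. A class on $\Ge_m^n$ is \textit{reduced} if it vanishes on the $n$ subtori $t_j=1$. The reduced classes form a natural direct summand. We use three known facts.

\smallskip
\noindent A) Rational motivic cohomology of weight $n$ is computed by a local complex $\Q(n)$. For every local complex $E$, evaluation on $\{t_1,\ldots,t_n\}$ identifies $\Hom(\Q(n),E)$ with the reduced part of $H^n(E(\Ge_m^n))$. This expresses the equivalence of rational effective \'etale motives with and without transfers \cite[Th\'eor\`eme B.1]{Ay}, together with \cite[Lecture 14]{MVW}.

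\smallskip
\noindent B) The complex $\Dh(n)$ is local, and $r_\Dh$ is induced by a morphism $\Q(n)\to\Dh(n)$, see \cite{HS}, \cite{BNT}.

\smallskip
\noindent C) The $n$-th Zariski cohomology sheaf $\Kh$ of $\Q(n)$ is the rational Milnor $K$-theory sheaf \cite[Theorem 1.1]{Ke}, so it is locally spanned by symbols of units. It is an \'etale sheaf with $\mathbb{A}^1$-invariant \'etale cohomology \cite[Lectures 13, 14, 24]{MVW}.

\begin{theorem} \label{t:cube}
We have $\Rh_n\subset\Ih_n$.
\end{theorem}

\begin{proof}
Consider $d\log:\Kh[-n]\to F^n$. We claim that the cochain $J(d\log\kappa)$ takes values in $\Ih_n$ for every $\kappa\in\Kh(U)$. After subdividing a given Nash $n$-simplex, we may assume by C) that $\kappa=\{a_1,\ldots,a_n\}$. Parametrize the simplex by a rational polynomial map from $[0,1]^n$. Then $a_j=e^{\ell_j}$ with $\ell_j\in\Lh([0,1]^n)$. By Stokes' theorem, the integral of $d\log\kappa$ is a signed sum of integrals of $\ell_1\,d\ell_2\wedge\cdots\wedge d\ell_n$ over the faces. This proves the claim. We obtain a morphism
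\[
\Dh'=\Cone\bigl(\Kh[-n]\to C^\bullet(-,\Ih_n)\bigr)[-1]\longrightarrow\Dh(n)\;.
\]
It factors through the complex $\Dh''=R\Gamma_{\text{\'et}}(-,\Dh')$, which is local by C). The cone of $\Dh'\to\Dh''$ comes from the higher cohomology of $\Kh$, so its cohomology lies in degrees $>n$.

The reduced part of $H^j(\Ge_m^n(\C),\Lambda)$ is $\Lambda$ for $j=n$ and zero otherwise. The image of $\{t_1,\ldots,t_n\}$ in it is $\RRe\,(2\pi i)^{1-n}(2\pi i)^n=0$. Hence the symbol lifts to a reduced class in $H^n(\Dh'(\Ge_m^n))$. The image of this class in $H^n(\Dh(n)(\Ge_m^n))$ has the same differential form as $r_\Dh\{t_1,\ldots,t_n\}$. Since both are reduced, they are equal by \eqref{eq:seq}. By A) and B), the regulator therefore factors as $\Q(n)\to\Dh''\to\Dh(n)$.

Now let $X,p,\xi,\gamma$ be as in the definition of $\Rh_n$. Since $p\le n$, we have $H^p(\Dh'(X_\bullet))=H^p(\Dh''(X_\bullet))$. So $r_\Dh(\xi)$ is represented by a cocycle $(d\log\kappa,\beta)$, where $\kappa\in\Kh(X_0)$, with $\kappa=0$ if $p<n$, and $\beta$ is an $\Ih_n$-valued cochain of total degree $p-1$ on $X_\bullet$. By assumption the class of $d\log\kappa$ in $F^nH^p$ is zero. As the complex $F^n$ starts in degree $n$, the form itself is zero. Thus $\beta$ is a cocycle which represents $(2\pi i)^{1-n}r_\Dh(\xi)$, and its value on $\gamma$ lies in $\Ih_n$.
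\end{proof}

\section{Passing from cubes to tori} \label{sec:5}

In this section we bring the elements of $\Ih_n$ into two normal forms. They come from the two averages
\[
I_1(\beta)=\int_{T^1}\sgn(\sin\theta)\,\beta\,d\mu\quad(t=e^{i\theta})\qquad\text{and}\qquad I_2(\beta)=\int_{T^2}\beta\,d\mu\;.
\]
All functions may depend on a parameter in a space $Z$ as in section \ref{sec:2}. The operator $d$ and the integrals do not act on this parameter.

We use the following change of variables repeatedly. Let $Y$ be $T^k$ or $[1,2]^k$, with coordinates $t_j$, and let $\omega_k=d\log t_1\wedge\cdots\wedge d\log t_k$. For $\ell_1,\ldots,\ell_k\in\Lh(Y\times Z)$ and $\epsilon\in\{0,1\}^k$ put $\Phi_\epsilon(t)=(t_je^{\epsilon_j\ell_j/N})_j$. By multilinearity,
\begin{equation} \label{eq:multi}
d\ell_1\wedge\cdots\wedge d\ell_k=N^k\sum_\epsilon(-1)^{k-|\epsilon|}\,\Phi_\epsilon^*\omega_k\;.
\end{equation}
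As the integer $N$ grows, $\Phi_\epsilon$ tends to the identity uniformly on a fixed complex neighbourhood of $Y\times Z$. For large $N$ it therefore has an inverse on a smaller fixed neighbourhood. This inverse is Nash, jointly with the parameter, and it tends to the identity as well.

\begin{lemma} \label{l:flat}
a) For $\ell_0,\ell_1,\ell_2\in\Lh(T^2\times Z)$ there is $\beta\in\Lh(T^2\times Z)$ with
\[
\int_{T^2}\ell_0\,d\ell_1\wedge d\ell_2=(2\pi i)^2I_2(\beta)\;.
\]
b) For $\ell_0,\ell_1\in\Lh(T^1\times Z)$ with $\ell_1=0$ at $t=\pm1$, there is $\beta\in\Lh(T^1\times Z)$ with
\[
\int_{T^1}\sgn(\sin\theta)\,\ell_0\,d\ell_1=2\pi i\,I_1(\beta)\;.
\]
One can choose $\beta$ arbitrarily close to $-\ell_1\,t\partial_t\ell_0$ in the $C^\infty$-topology.
\end{lemma}

\begin{proof}
a) The cycles $\Phi_\epsilon(T^2)$ and $T^2$ are homotopic in the domain of $\ell_0\circ\Phi_\epsilon^{-1}$. By Cauchy's theorem,
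\[
\int_{T^2}\ell_0\,\Phi_\epsilon^*\omega_2=\int_{T^2}(\ell_0\circ\Phi_\epsilon^{-1})\,\omega_2\;.
\]
Now apply \eqref{eq:multi}.

b) The map $\Phi=\Phi_1$ fixes $\pm1$, so the same argument applies to each half circle. It gives $\beta=N(\ell_0\circ\Phi^{-1}-\ell_0)$. As $N\to\infty$, this converges to $-\ell_1\,t\partial_t\ell_0$ uniformly on a complex neighbourhood.
\end{proof}

\begin{lemma} \label{l:one}
For $\ell,\ell'\in\Lh([0,1]\times Z)$ and $r\in\{1,2\}$ there is $\beta\in\Lh(T^r\times Z)$ with
\[
\int_0^1\ell\,d\ell'=2\pi i\,I_r(\beta)\;.
\]
\end{lemma}

\begin{proof}
Call an integral $\int_a^b\ell\,d\ell'$ \textit{special} if $\ell'(a)=\ell'(b)$. If $\ell(a)=\ell(b)=0$, then integration by parts turns it into a special one. We first reduce to special integrals.

By interpolation, $\ell$ is the sum of a function vanishing at $0$ and a function vanishing at $1$. By symmetry we may assume that $\ell(0)=0$. Choose $\lambda,\lambda'\in\Lh([0,1]\times Z)$ whose values at $0,\frac12,1$ are $0,0,\ell(1)$ and $\ell'(0),\ell'(1),\ell'(1)$ respectively. Then
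\[
\int_0^1\ell\,d\ell'=\int_0^1\ell\,d(\ell'-\lambda')+\int_0^1(\ell-\lambda)\,d\lambda'+\int_0^{1/2}\lambda\,d\lambda'+\int_{1/2}^1\lambda\,d\lambda'\;.
\]
The first and last terms are special, and the other two become so after integration by parts. After rescaling the interval and subtracting $\ell'(0)$, we may thus assume that $\ell'(0)=\ell'(1)=0$.

For $r=1$ substitute $s=(2-t-t^{-1})/4$. The upper half circle runs through $[0,1]$ forwards and the lower one backwards. So the assertion follows from Lemma \ref{l:flat} b).

For $r=2$ we divide $\ell'$ by a large integer. We may then assume that $a=e^{\ell'}=1-s(1-s)g$ with a Nash function $g$ satisfying $|g|<1$. On the sphere
\[
S=\{(s,w)\in\R\times\C\mid|w|^2=s(1-s)\}
\]
put $v=\bar wg$. Then $a=1-wv$ and $|w|,|v|\le\frac12$. The functions $(1-w)/a$ and $w(1-v)/a$ have sum $1$, so their differentials have wedge product zero. Since also $d\log(1-w)\wedge d\log w=0$, we obtain for $w\ne0$
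\[
d\ell'\wedge d\log w=d\ell_1\wedge d\ell_2\;,\quad\ell_1=\log(1-w)-\ell'\;,\quad\ell_2=\log(1-v)-\ell'\;.
\]
This is the familiar expression of a Dennis-Stein symbol \cite{DeS} as a Steinberg symbol. The left side equals $i\,d\ell'\wedge d\arg w$, while $\ell_1$ and $\ell_2$ are smooth on all of $S$. With the orientation $ds\wedge d\arg w$ we get
\[
\int_S\ell\,d\ell_1\wedge d\ell_2=2\pi i\int_0^1\ell\,d\ell'\;.
\]
There is a map $T^2\to S$ of degree one with Nash components. To find it, approximate a continuous map of degree one by trigonometric polynomials with rational coefficients and project radially to $S$. We pull back along this map and apply Lemma \ref{l:flat} a).
\end{proof}

Write $I_r^{\,k}$ for the functional on $(T^r)^k$ which applies $I_r$ in each factor.

\begin{theorem} \label{t:torus}
For $\ell_0,\ldots,\ell_k\in\Lh([0,1]^k\times Z)$ and $r\in\{1,2\}$ there is $\beta\in\Lh(T^{rk}\times Z)$ with
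\[
\int_{[0,1]^k}\ell_0\,d\ell_1\wedge\cdots\wedge d\ell_k=(2\pi i)^k\,I_r^{\,k}(\beta)\;.
\]
\end{theorem}

\begin{proof}
We use induction on $k$, for all $Z$ at once. The case $k=0$ is trivial. Translate the cube to $Y=[1,2]^k$. By \eqref{eq:multi} it suffices to treat $\int_Y\ell_0\,\Phi^*\omega_k$ for $\Phi=\Phi_\epsilon$ and large $N$. There is a convex neighbourhood $U$ of $[1,2]$ in the right half plane such that $\ell_0\circ\Phi^{-1}$ is defined on $U^k$ and $\Phi(Y)\subset U^k$. On $U^k$ set
\[
G(y)=\int_1^{y_1}\ell_0\bigl(\Phi^{-1}(\zeta,y_2,\ldots,y_k)\bigr)\,d\log\zeta\;.
\]
Then $d(G\,d\log y_2\wedge\cdots\wedge d\log y_k)=(\ell_0\circ\Phi^{-1})\,\omega_k$. Denote the components of $\Phi$ by $\phi_j$. Stokes' theorem gives
\[
\int_Y\ell_0\,\Phi^*\omega_k=\sum_{Y'}\pm\int_{Y'}(G\circ\Phi)\,d\log\phi_2\wedge\cdots\wedge d\log\phi_k\;,
\]
where $Y'$ runs over the faces of codimension one.

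The substitution $\zeta=1+s(\phi_1-1)$ shows that on $Y'$ we have $G\circ\Phi=\int_0^1\ell\,d\ell'$ with $\ell,\ell'\in\Lh([0,1]\times Y'\times Z)$. By Lemma \ref{l:one} with parameter space $Y'\times Z$, this equals $2\pi i\,I_r(\beta')$ for some $\beta'\in\Lh(T^r\times Y'\times Z)$. Now interchange $I_r$ with the integral over $Y'$. Since $\log\phi_j\in\Lh(Y'\times Z)$, the induction hypothesis applies with parameter space $T^r\times Z$.
\end{proof}

Let $h=\sin\theta_1\cdots\sin\theta_k$ on $T^k$ and $I=I_1^{\,k}$, so that $I(\phi)=\int\sgn(h)\,\phi\,d\mu$. We call $\phi$ \textit{odd} if it is odd in every $\theta_j$. Taking the real part and antisymmetrizing defines a projection $\Pi$ onto the real odd functions. It preserves $\Lh(T^k)$, it is continuous in the $C^k$-norm, and $I(\Pi\phi)=\RRe I(\phi)$. An odd function vanishes whenever some $\theta_j\in\pi\Z$. Integrating $\partial_{\theta_1}\cdots\partial_{\theta_k}\phi$ therefore gives
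\begin{equation} \label{eq:odd}
|\phi|\le(\pi/2)^k\,\|\phi\|_{C^k}\,|h|\quad\text{for odd}\ \phi\;.
\end{equation}

\begin{lemma} \label{l:pos}
There are a real $\lambda_0\in\Lh(T^k)$ and a constant $\delta>0$ such that $\sgn(h)\lambda_0\ge\delta|h|$ and $I(\lambda_0)=\log2$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{t:torus} with $\ell_0=\log2$ and with functions $\ell_j$ of the $j$-th coordinate alone which go from $0$ to $2\pi i$. After applying $\Pi$ we get a real odd $\lambda_1\in\Lh(T^k)$ with $I(\lambda_1)=\log2$. It remains to correct its sign.

Let $\mathcal{E}$ be the closure of the group $\Lh(T^k)\cap\ker I$ in $C^k(T^k)$. Suppose that $\ell,\ell'\in\Lh(T^k)$ both vanish at $t_j=\pm1$. The integral of $d(\ell\ell')$ over each half circle in the variable $t_j$ is zero. Adding the functions given by Lemma \ref{l:flat} b) for $(\ell,\ell')$ and $(\ell',\ell)$, we see that $-t_j\partial_{t_j}(\ell\ell')\in\mathcal{E}$. Take
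\[
\ell=N\log(1+N^{-1}p\sin\theta_j)\quad\text{and}\quad\ell'=N\log(1+N^{-1}\sin\theta_j)\;,
\]
where $p$ is a Laurent polynomial over $\Q(i)$, and let $N\to\infty$. It follows that $\mathcal{E}$ contains $\partial_{\theta_j}(p\sin^2\theta_j)$ for every trigonometric polynomial $p$.

In one variable, an odd trigonometric polynomial in $\ker I_1$ is the derivative of an even one vanishing at $0$ and $\pi$, and the latter is divisible by $\sin^2\theta$. On the $k$-fold tensor product, the kernel of $I$ is the sum of the kernels of $I_1$ in the individual factors. Hence $\mathcal{E}$ contains all odd trigonometric polynomials in $\ker I$. Since $I(h)>0$, these are dense among the smooth odd functions in $\ker I$.

In particular, $2\delta h-\lambda_1\in\mathcal{E}$ for $2\delta=\log2/I(h)$. Choose $\lambda_2\in\Lh(T^k)\cap\ker I$ sufficiently close to this function and set $\lambda_0=\lambda_1+\Pi\lambda_2$. Then $|\lambda_0-2\delta h|\le\delta|h|$ by \eqref{eq:odd}.
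\end{proof}

\begin{cor} \label{c:normal}
Let $c\in\Ih_n$ and $k=n-1$. There are real functions $\lambda\in\Lh(T^k)$ and $\tilde\lambda\in\Lh(T^{2k})$ and an integer $N$ such that
\[
c=\int_{T^k}|\lambda|\,d\mu-N\log2=\int_{T^{2k}}\tilde\lambda\,d\mu\;.
\]
\end{cor}

\begin{proof}
The second formula is the real part of Theorem \ref{t:torus} for $r=2$. For $r=1$ the theorem gives $c=I(\beta)$ with $\beta\in\Lh(T^k)$ real and odd. By \eqref{eq:odd} and Lemma \ref{l:pos}, we have $\sgn(h)\lambda=|\lambda|$ for $\lambda=\beta+N\lambda_0$ and large $N$. Hence $\int|\lambda|\,d\mu=I(\lambda)=c+N\log2$.
\end{proof}

\section{Passing from tori to Mahler measures} \label{sec:6}

In this section we realize the integrals of Corollary \ref{c:normal} by polynomials over $\Q$. The norm of an algebraic function involves all its branches, and we have to single out one of them.

Fix a real $\lambda\in\Lh(T^k)$ and put $\rho=e^{\lambda/2}$. Let $A=\Q[t_1^{\pm1},\ldots,t_k^{\pm1}]$, and let $B$ be the integral closure of $A$ in the field $L=\Q(t_1,\ldots,t_k,i,\rho)$ of meromorphic functions near $T^k$. The ring $B$ is finite over $A$. Its elements are locally bounded, so they are Nash functions on $T^k$. Complex conjugation on $T^k$ defines an automorphism $b\mapsto b^*$ of $B$, with $t_j^*=t_j^{-1}$, $i^*=-i$ and $\rho^*=\rho$.

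Consider the finite map $\varpi:\Hom(B,\C)\to(\C^\times)^k$ and the compact set $\Omega=\varpi^{-1}(T^k)$. Evaluation of functions gives a holomorphic section of $\varpi$ near $T^k$. The analytic space $\Hom(B,\C)$ is normal of dimension $k$, hence locally irreducible. So the image of the section is open, and $\varpi$ is a local isomorphism along it. This is the argument of Artin and Mazur \cite{AM}.

Let $\Sigma\subset\Omega$ be the image of $T^k$ under the section, and let $\overline\Sigma$ be its complex conjugate. Both sets are open and closed in $\Omega$, and they are disjoint because $i\in B$. Put $\Omega'=\Omega\setminus(\Sigma\cup\overline\Sigma)$. Composition with $*$ preserves $\Omega$ and interchanges $\Sigma$ and $\overline\Sigma$, so it preserves $\Omega'$.

\begin{lemma} \label{l:select}
For every $\varepsilon>0$ there is $q\in B$ with $q\rho,q\rho^{-1}\in B$ such that $q$ is real with $|q-1|<\varepsilon$ on $\Sigma\cup\overline\Sigma$, and $|q|,|q\rho|,|q\rho^{-1}|<\varepsilon$ on $\Omega'$.
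\end{lemma}

\begin{proof}
The rational functions $\rho^{\pm1}$ are holomorphic at the points of $\Sigma$. They are therefore regular there, since the analytic local ring is faithfully flat over the algebraic one. Hence the ideal $\{b\in B\mid b\rho^{\pm1}\in B\}$ has no common zero on $\Sigma$. If the $b_j$ generate this ideal, then $b=\sum b_jb_j^*$ lies in it and is positive on $\Sigma\cup\overline\Sigma$.

Next, $B\otimes\C$ is dense in the continuous functions on $\Omega$. Indeed, a continuous function can be interpolated exactly on each finite fibre of $\varpi$. By properness the interpolant approximates it on the nearby fibres. We glue finitely many interpolants by a partition of unity on $T^k$, which we approximate by Laurent polynomials.

Let $\phi$ be $b^{-1/2}$ on $\Sigma\cup\overline\Sigma$ and $0$ on $\Omega'$. Since $\phi$ commutes with complex conjugation, it can be approximated by elements of $B\otimes\R$, and hence by elements $u\in B$. For a good enough approximation, $q=buu^*$ has all the required properties.
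\end{proof}

The next lemma serves to change the sign of a Mahler measure.

\begin{lemma} \label{l:neg}
There is a polynomial $W\in\Q[q,z^{\pm1},y]$ such that, for complex $q$ near $0$ or $1$, the polynomial $W(q,\cdot,\cdot)$ has no zero on $T^2$ and
\[
m(W(q,\cdot,\cdot))=\begin{cases}0&\text{for $q$ near $0$}\\ \log2-\log|q|&\text{for $q$ near $1$}\;.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $w_\pm$ be the roots of $w(w-q)=z/8$, and set
\[
W=(y-y_+)(y-y_-)\quad\text{with}\quad y_\pm=2q(1+w_\pm-q)^3/w_\pm^2\;.
\]
Since $w_\pm^{-1}=8(w_\pm-q)/z$, the coefficients of $W$ lie in $\Q[q,z^{\pm1}]$. For $q$ near $0$ and $|z|=1$ we have $|y_\pm|<1$, which gives the first case.

For $q=1$ we have $y_\pm=1\pm\sqrt{1+z/2}$, and $|\sqrt{1+z/2}-1|<0.3$ for $|z|\le1$. For $q$ near $1$ it follows that $|y_-|<1$ on $|z|=1$, while $y_+$ is holomorphic with $|y_+|>1$ on $|z|\le1$. By Jensen's formula and the mean value property, the Mahler measure is the value of $\log|y_+|$ at $z=0$. There $w_+=q$ and $y_+=2/q$.
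\end{proof}

\begin{theorem} \label{t:norm}
Let $\lambda\in\Lh(T^k)$ be real.\\
a) There are Laurent polynomials $P,Q$ over $\Q$ in $k+1$ variables without zeros on $T^{k+1}$ such that $m(P)-m(Q)=\int\lambda\,d\mu$.\\
b) There is a Laurent polynomial $P$ over $\Q$ in $k+2$ variables without zeros on $T^{k+2}$ such that $m(P)=\int\lambda\,d\mu$.\\
c) There are a non-zero Laurent polynomial $P$ over $\Q$ in $k+1$ variables and a real $\lambda'\in\Lh(T^k)$ such that $m(P)=\int|\lambda|\,d\mu+\int\lambda'\,d\mu$.
\end{theorem}

\begin{proof}
For $F\in B[z^{\pm1},y]$, the norm $\Nm F$ from $L$ to $\Q(t_1,\ldots,t_k)$ has coefficients in $A$. For $t$ outside a proper subvariety we have $(\Nm F)(t)=\prod_{\varpi(x)=t}x(F)$. The sheets $\Sigma$ and $\overline\Sigma$ contribute equally to the Mahler measure, so
\begin{equation} \label{eq:norm}
m(\Nm F)=\int_{T^k}\Bigl(2m(F(t))+\sum_{x\in\Omega',\,\varpi(x)=t}m(x(F))\Bigr)d\mu(t)\;.
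\end{equation}
Suppose that no $x(F)$ with $x\in\Omega$ vanishes on the torus. By compactness $|\Nm F|$ is then bounded below on a dense subset of the torus, so $\Nm F$ has no zero there.

Choose an integer $M\ge3$ with $M\rho>2$ on $T^k$. Choose $q$ by Lemma \ref{l:select}, with $\varepsilon<\min(1/4,1/M)$ so small that Lemma \ref{l:neg} applies to all values of $q$ on $\Omega$.

a) Let $P=\Nm(y-Mq\rho)$ and $Q=\Nm(y-Mq)$. The roots $Mq\rho$ and $Mq$ have modulus $>1$ on $\Sigma\cup\overline\Sigma$ and $<1$ on $\Omega'$. So $P$ and $Q$ have no zeros on the torus, and \eqref{eq:norm} gives
\[
m(P)=2\int\log(Mq)\,d\mu+\int\lambda\,d\mu\;,\qquad m(Q)=2\int\log(Mq)\,d\mu\;.
\]

b) By Lemma \ref{l:neg}, $P'=\Nm W(q,z,y)$ has no zeros on the torus and $m(P')=2\int\log(2/q)\,d\mu$. With $P$ from a), the polynomial $PP'/(4M^2)$ is as required.

c) Let $F=q\rho\,y^2-y+q\rho^{-1}$. On $\Sigma$ its roots are $u/\rho$ with $qu^2-u+q=0$. Since $q$ is real and $q>1/2$, we have $|u|=1$. Hence
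\[
m(F(t))=\log(q\rho)+2\log^+(\rho^{-1})=\log q+\tfrac12|\lambda|\;.
\]
Put $g(\zeta)=(1+\sqrt{1-4\zeta^2})/2$ for $|\zeta|<1/2$. On $\Omega'$ we have the factorization $F=(q\rho\,y-g(q))(y-q\rho^{-1}/g(q))$. As $|g|>1/2$, it shows that $m(x(F))=\log|g(x(q))|$. So the sum in \eqref{eq:norm} is almost everywhere the real part of
\[
\nu(t)=\frac1{2\pi i}\int_{|\zeta|=1/4}\log g(\zeta)\;d_\zeta\log\Nm(\zeta-q)(t)\;.
\]
This function is holomorphic near $T^k$, because $|q|\ne1/4$ on $\Omega$. Moreover $e^\nu$ is a product of values of $g$ at roots of $\Nm(\zeta-q)$, so it is algebraic. Thus $\nu\in\Lh(T^k)$, and we take $P=\Nm F$ and $\lambda'=2\log q+\RRe\nu$.
\end{proof}

\section{Mahler measures, operator determinants and $L$-values} \label{sec:7}

We now combine the previous sections. Write $\Z[\Z^d]$ and $\Q[\Z^d]$ for the rings of Laurent polynomials in $d$ variables.

\begin{theorem} \label{t:main}
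For $n\ge1$ and $c\in\R$ the following are equivalent:\\
a) $c\in\Rh_n$,\\
b) $c=m(P)-m(Q)$ for some non-zero $P,Q\in\Z[\Z^n]$.\\
If these conditions hold, then also:\\
c) $c=m(P)$ for some non-zero $P\in\Q[\Z^{n+1}]$,\\
d) $c=m(P)-m(Q)$ for some $P,Q\in\Z[\Z^{2n-1}]$ without zeros on $T^{2n-1}$,\\
e) $c=m(P)$ for some $P\in\Q[\Z^{2n}]$ without zeros on $T^{2n}$.
\end{theorem}

\begin{proof}
Theorem \ref{t:direct} shows that b) implies a). Conversely, let $c\in\Rh_n$ and $k=n-1$. By Theorem \ref{t:cube} we have $c\in\Ih_n$. The first formula of Corollary \ref{c:normal} and Theorem \ref{t:norm} c) give
\[
c=m(P_0)+\int_{T^k}\lambda''\,d\mu\;,
\]
with $0\ne P_0\in\Q[\Z^n]$ and the real function $\lambda''=-\lambda'-N\log2\in\Lh(T^k)$. Parts a) and b) of Theorem \ref{t:norm}, applied to $\lambda''$, yield b) and c). Applied to the function $\tilde\lambda\in\Lh(T^{2k})$ of Corollary \ref{c:normal}, they yield d) and e). In b) and d) we multiply $P$ and $Q$ by a common denominator.
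\end{proof}

This proves \eqref{eq:main} and \eqref{eq:all}. A principal algebraic $\Z^d$-action is expansive if its polynomial has no zero on $T^d$. So d) says that every element of $\Rh_n$ is a difference of two entropies of expansive actions.

\begin{rem}
For $n=1$ the number of variables in c) is optimal. If $0\ne P\in\Q[t]$, then every conjugate of $e^{m(P)}$ is, up to sign, the leading coefficient of $P$ times a product of some of its roots. Its modulus is therefore at most $e^{m(P)}$. So $\log((\sqrt5-1)/2)\in\Rh_1$ is not of the form $m(P)$. Nor can $\Q$ be replaced by $\Z$ in c), since integer polynomials have non-negative Mahler measure.
\end{rem}

We can now extend the description \eqref{eq:DT} to polynomials with arbitrary zeros on the torus.

\begin{cor} \label{c:det}
Let $f$ be any non-zero Laurent polynomial in $d$ variables with algebraic coefficients, and put $D=2d-1$. There is a quotient $g$ of two elements of $\Z[\Z^D]$, both without zeros on $T^D$, such that
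\begin{align*}
m(f)=\log{\det}_{\Nh\Z^D}(g)&=\RRe\Delta_{\tau^D}(\{T^D\}\cdot g)\\
&=\langle r_\Dh\{g,t_1,\ldots,t_D\},(2\pi i)^{-D}[T^D]\rangle\;.
\end{align*}
\end{cor}

\begin{proof}
By Theorem \ref{t:direct} we have $m(f)\in\Rh_d$. Choose $P,Q$ as in Theorem \ref{t:main} d), and multiply them by monomials so that they have logarithms on $T^D$. Formula \eqref{eq:DT}, which is \cite[Corollary 5.4 and \S\,6]{DT}, holds for $P$ and for $Q$. All its terms are additive, so we can take $g=P/Q$.
\end{proof}

Finally, each number that is known to be a regulator is now known to be a Mahler measure.

\begin{cor} \label{c:L}
Let $n\ge2$. Each of the following numbers is the Mahler measure of an element of $\Q(t_1,\ldots,t_n)$, and also of an element of $\Q[t_1,\ldots,t_{n+1}]$:\\
a) $L'(E,2-n)$, for every elliptic curve $E/\Q$,\\
b) $L'(\chi,1-n)$, for every real primitive Dirichlet character $\chi$ with $\chi(-1)=(-1)^{n-1}$,\\
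c) for $n=2$, the number $\mathrm{vol}(M)/\pi$, for every complete oriented hyperbolic $3$-manifold $M$ of finite volume.
\end{cor}

\begin{proof}
By Theorem \ref{t:main} it suffices to know that these numbers lie in $\Rh_n$. In a), the curve $E$ is modular \cite{BCDT}. Beilinson's theorem on modular curves \cite{Be2}, \cite[\S\,5]{DS} then gives a class in $H^2_\Mh(E,\Q(n))$ whose regulator, paired with a suitable rational $1$-cycle, is a non-zero rational multiple of $L'(E,2-n)$. In b), the same holds for a cyclotomic class in $H^1_\Mh(\oQ,\Q(n))$ by \cite{Be1}. In c), the manifold defines a class in $K_3(\oQ)_\Q=H^1_\Mh(\oQ,\Q(2))$ whose regulator in $\R(1)$ is a non-zero rational multiple of $i\,\mathrm{vol}(M)$, see \cite{Go}.
\end{proof}

\end{document}
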